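\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mbar}{\overline{M}}
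\newcommand{\pt}{\mathrm{pt}}
\newcommand{\br}[1]{\left\langle#1\right\rangle}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\tr}{tr}

\title[The Quantum Spectrum of a Fano Manifold]{The Quantum Spectrum of a Fano Manifold Never Collapses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the eigenvalues of quantum multiplication by the first Chern class of a Fano manifold depend on the complexified K\"ahler parameter. We prove that no cancellation among Gromov--Witten invariants can make them all coincide. Their spread is bounded below, uniformly on the K\"ahler moduli space, in terms of the Novikov monomials of movable curves. It follows that the spectrum determines the K\"ahler parameter up to finitely many choices. This is an analogue, for all Fano manifolds, of the finiteness of the Lyashko--Looijenga map and of the Duistermaat--van der Kallen theorem. The proof combines quantum Steenrod operations with Mochizuki's semisimplicity theorem for irregular connections.
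\end{abstract}

\maketitle
{\small \tableofcontents}

\section{Introduction}
The behavior of Gromov--Witten theory at a wall of the K\"ahler cone depends on the discrepancy of the wall. At a crepant toric wall the quantum differential equation has regular singularities, and the two sides are related by analytic continuation \cite{CIJ}. At a discrepant toric wall it has an irregular singularity, and Acosta and Shoemaker \cite{AS} showed that the two sides are related by asymptotic expansion.

The irregular behavior is governed by the eigenvalues of quantum multiplication by $c_1$, the \emph{quantum spectrum}. These eigenvalues are the exponential growth rates of the solutions. They also separate the summands in Iritani's decomposition theorems \cite{Ir1, Ir2} and in the theory of atoms \cite{KKPY}. For a single toric wall they are explicit multiples of a root of one Novikov variable, so the irregularity can be read off from the equation.

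For a general variety with several Novikov variables there is no such formula. The coefficients of the characteristic polynomial are sums over many curve classes, and at complex values of the parameters the terms may cancel. It is then conceivable that all the eigenvalues collide for a special $B$-field, so that a discrepant wall behaves as if it were crepant. It is also conceivable that the spectrum stays constant along a curve in the K\"ahler moduli space. We show that on the K\"ahler moduli space of a Fano manifold neither happens.

\subsection{The main result}
Let $X$ be a complex Fano manifold of positive dimension, and put $c = c_1(X)$. Let $\Lambda = H_2(X, \ZZ)/\text{torsion}$. The small quantum product $*_q$ on the even cohomology of $X$ is parametrized by the torus $T = \spec \CC[\Lambda]$. Write
\[ \chi(q; \lambda) = \det(\lambda - c\, *_q). \]
Let $\Mov(X) \subset \NE(X) \subset \Lambda \otimes \RR$ be the cone of movable curves and the Mori cone. For a rational polyhedral cone $P \subset \NE(X)$, the affine toric variety $\spec \CC[P \cap \Lambda]$ has a unique torus-fixed point, which we call its vertex.

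\begin{theorem}[Theorems~\ref{t:index} and~\ref{t:general}]\label{t:main1}
There are a rational polyhedral cone $P$ with $\Mov(X) \subset P \subset \NE(X)$ and a monic factor $\chi_0$ of $\chi$ with coefficients in $\CC[P \cap \Lambda]$ such that the vertex is the only point of $\spec \CC[P \cap \Lambda]$ at which all roots of $\chi_0$ coincide. If $X$ has index at least two, one can take $\chi_0 = \chi$.
\end{theorem}

We do not assume that quantum cohomology is semisimple or that $X$ has a mirror.

\subsection{Consequences}
Let $\delta(q)$ be the largest distance between two eigenvalues of $c\, *_q$, and let $\rho$ be the Picard number of $X$.

\begin{theorem}[Theorem~\ref{t:cons}]\label{t:main2}
Let $X$ be a Fano manifold of positive dimension.
\begin{enumerate}
\item There is a constant $\kappa > 0$ such that $\delta(q) \geq \kappa\, |q^\beta|^{1/(c \cdot \beta)}$ for all $q \in T$ and all non-zero $\beta \in \Mov(X) \cap \Lambda$.
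\item The map $q \mapsto \chi(q; \lambda)$ has finite fibers on $T$.
\item The operator $c\, *_q$ has at least two distinct eigenvalues for every $q \in T$. The locus where it has at most $j$ distinct eigenvalues has dimension at most $j - 1$. In particular it has at least $\rho + 1$ for general $q$.
\end{enumerate}
\end{theorem}

The proof runs as follows. Reduction modulo $p$ shows that the eigenvalues control the irregularity of the quantum connection along every toric boundary divisor. A summand of the connection therefore extends over a toric variety determined by its spectrum. Suppose its eigenvalues collide at a point of some torus orbit. Then it has regular singularities on a one-parameter orbit through that point. Mochizuki's theorem turns this information about one curve into a statement about the whole torus orbit: every simple constituent is a rank one exponential. If the index is at least two this is already a contradiction. In general we show that these exponentials split off, and that the splitting propagates from the boundary to all of $T$.

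\subsection{Relation to earlier work}
For a toric Fano manifold the eigenvalues are the critical values of a Laurent polynomial. Duistermaat and van der Kallen \cite{DvdK} proved that a Laurent polynomial whose Newton polytope contains the origin in its interior has a non-zero critical value, whatever its coefficients. For a simple singularity, the map sending an unfolding parameter to the set of critical values is finite, by the work of Lyashko and Looijenga \cite{Lo, He}. These two theorems are the models for ours. Their proofs use the function whose critical values are being studied, and no such function is known for a general Fano manifold.

The quantum spectrum at $q = 1$ is the subject of Conjecture~$\cO$ and the Gamma conjectures \cite{GGI}. Its dependence on $q$ is studied in examples in \cite{GHIKLS}. As far as we know, it had not been shown that $c\, *_q$ is non-nilpotent for every Fano manifold and every $q \in T$.

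Two of our tools come from elsewhere. Section~\ref{s:steenrod} is a several-variable version of Chen's proof \cite{Ch} of the exponential type conjecture, which was first proved under an additional hypothesis by Pomerleano and Seidel \cite{PS}. Chen's argument rests on the work of Seidel and Wilkins \cite{SW} and on the comparison with $p$-curvature proposed by Lee \cite{Lee}. The positivity of point descendants in Section~\ref{s:period} is in the spirit of \cite{St, Man, PD}. We include a proof of the form that we need.

\begin{remark}
We do not prove that $P = \NE(X)$. Our results therefore leave open whether every birational extremal ray contributes a non-zero eigenvalue, and they do not give a wall-crossing formula for general birational maps. We also do not treat orbifolds or varieties that are not Fano.
\end{remark}

\begin{remark}
What we prove directly is that $P$ contains the class of every free rational curve. A recent preprint of Xu \cite{Xu} is used only to deduce that $P$ contains $\Mov(X)$. Parts (2) and (3) of Theorem~\ref{t:main2} do not depend on it.
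\end{remark}

\section{Gromov--Witten theory}
This section fixes notation and collects the geometric input. See \cite{CK} for background.

\subsection{Invariants}
Let $n = \dim X$ and $H = H^{ev}(X, \CC)$, with Poincar\'e pairing $(\,\cdot\,,\,\cdot\,)$ and dual bases $\{\phi_a\}$, $\{\phi^a\}$. Let $\mu$ act on $H^{2k}$ by multiplication by $k$. For $\beta \in \Lambda$, the bracket $\br{\,\cdots}_\beta$ denotes the genus zero descendant invariant, summed over the integral classes above $\beta$.

\begin{notation}
We grade $\CC[\Lambda][\lambda]$ by $\deg q^\beta = c \cdot \beta$ and $\deg \lambda = 1$. A class $D \in \Lambda^\vee$ defines a derivation $\partial_D q^\beta = (D \cdot \beta) q^\beta$ and a one-parameter subgroup $\epsilon \mapsto \epsilon^D$ of $T$. We write $t \cdot q$ for $t^c q$, and we call the map $t \mapsto t \cdot q$ from $\CC^*$ the \emph{line through $q$}. The \emph{support} of a series $\sum a_\beta q^\beta$ is the set of $\beta$ with $a_\beta \neq 0$. A \emph{connection} is an algebraic vector bundle with a flat algebraic connection, which may be irregular at infinity.
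\end{notation}

\subsection{Quantum cohomology and the quantum connection}
Since $X$ is Fano, the structure constants of $*_q$ lie in $\ZZ[\NE(X) \cap \Lambda]$ in an integral basis. They satisfy
\begin{equation}\label{e:homog}
D *_{t \cdot q} = t^{1 - \mu} \circ (D *_q) \circ t^{\mu}, \qquad D \in \Lambda^\vee.
\end{equation}
The \emph{quantum connection} $\cM$ is the bundle $H \otimes \cO_T$ with $\nabla_D = \partial_D - D*$. Let $N_D$ be cup product by $D$. The series
\[ \Psi(q)\alpha = \alpha + \sum_{\beta \neq 0} \sum_a q^\beta \br{\frac{\alpha}{1 - \psi}, \phi_a}_\beta \phi^a \]
converges on $T$, is invertible, and satisfies
\begin{equation}\label{e:fund}
\nabla_D \circ \Psi = \Psi \circ (\partial_D - N_D).
\end{equation}
So the monodromy of $\cM$ consists of the commuting unipotent operators $\exp(2\pi i N_D)$. Every subconnection has the form $\Psi(V \otimes \cO^{an})$, where $V \subset H$ is stable under all $N_D$.

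The polynomial $\chi$ is homogeneous. Its monic factors are homogeneous, and their coefficients lie in the normal ring $\CC[\NE(X) \cap \Lambda]$.

\begin{lemma}\label{l:du}
Near a general point of $T$, every joint eigenvalue of the operators $D*$ has the form $D \mapsto \partial_D u$, where $u$ is the corresponding eigenvalue of $c\,*$.
\end{lemma}

\begin{proof}
Let $\{D_i\}$ be a basis of $\Lambda^\vee$ with dual coordinates $q_i$. The form $\theta = \sum_i (D_i *)\, dq_i/q_i$ is closed by the divisor equation. Let $\Pi$ project onto a joint generalized eigenspace. The joint eigenvalue is the one-form $\eta = \tr(\Pi \theta)/\rk \Pi$. With respect to $\Pi$, the form $d\Pi$ is off-diagonal and $\theta$ is block diagonal, so $d\eta = 0$. By \eqref{e:homog}, $\eta$ is homogeneous of degree one. Cartan's formula then gives $\eta = d(\eta(\partial_c)) = du$.
\end{proof}

\subsection{The quantum period}\label{s:period}
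The \emph{quantum period} is
\[ G(q) = (\Psi(q)\, \pt, 1) = \sum_\beta G_\beta q^\beta. \]
Here $G_0 = 1$, and $G_\beta = \br{\pt\, \psi^{c \cdot \beta - 2}}_\beta$ if $c \cdot \beta \geq 2$. The other coefficients vanish. We call $\beta$ \emph{free} if it is the class of a non-constant map $f: \PP^1 \to X$ with $f^*TX$ globally generated. A free class has degree at least two, and its positive multiples are free.

Fix a very general point $x \in X$, so that every rational curve through $x$ is free \cite[II.3.11]{Ko}. Let $M_\beta(x)$ be the fiber over $x$ of the evaluation map $\Mbar_{0,1}(X, \beta) \to X$.

\begin{proposition}\label{p:pos}
Let $\beta \neq 0$. Then $G_\beta > 0$ if $\beta$ is free, and $G_\beta = 0$ otherwise.
\end{proposition}

\begin{proof}
Put $k = c \cdot \beta$. Embed $X$ in $\PP^M$ with $x = [1:0:\cdots:0]$, and let $e$ be the degree of $\beta$. Let $\cG \subset \Mbar_{0,0}(X \times \PP^1, (\beta, 1))$ be the locus of maps that have no vertical component over $0 \in \PP^1$ and take the value $x$ there. Its virtual dimension is $k$.

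Let $\Aff$ be the affine space of $(M+1)$-tuples of polynomials of degree at most $e$ with value $(1, 0, \ldots, 0)$ at $0$. Givental's map \cite{Gi}, which replaces vertical trees by base points, restricts to a proper $\CC^*$-equivariant map $\varphi: \cG \to \Aff$. If $z$ is the weight of $T_\infty \PP^1$, the weights of $\Aff$ are positive multiples of $z$. The fixed locus of $\cG$ is $M_\beta(x)$, and its normal Euler class is $z(z - \psi)$. By virtual localization \cite{GP}, $G_\beta z^{-k}$ is the equivariant multiplicity of $\varphi_*[\cG]^{vir}$ at the fixed point of $\Aff$.

A boundary point of $\cG$ consists of a map $f: \PP^1 \to X$ of class $\beta'$ with $f(0) = x$, and one or more trees of classes $\beta_i$ attached at points $p_i$. Given these classes, its image under $\varphi$ depends only on $f$ and the $p_i$. The map $f$ is free or constant, so it moves in a family of dimension $c \cdot \beta'$. The non-free rational curves of degree at most $k$ lie in a closed set $Z$ with $x \notin Z$. If $f(p_i) \in Z$, there are finitely many choices for $p_i$ once $f$ is fixed. Otherwise the $i$th tree contains a free curve, so $c \cdot \beta_i \geq 2$. Each boundary stratum therefore has image of dimension at most
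\[ c \cdot \beta' + \#\{i \mid c \cdot \beta_i \geq 2\} < k. \]

The complement of the boundary is smooth of dimension $k$, and $\varphi$ embeds it. It is non-empty exactly when $\beta$ is free. Hence $\varphi_*[\cG]^{vir}$ is the class of the closure of its image. A non-zero effective invariant cycle in $\Aff$ has positive equivariant multiplicity.
\end{proof}

\begin{lemma}\label{l:nonexp}
Suppose $c \cdot \beta = 1$. Then $\sum_{k \geq 0} G_{k\beta} t^k$ is not of the form $e^{at}R(t)$ with $a \neq 0$ and $R$ a polynomial.
\end{lemma}

\begin{proof}
Let $p$ be a prime. We claim that no point of $M_{p\beta}(x)$ has an automorphism of order $p$. Suppose such an automorphism moves a component. Then it permutes $p$ disjoint subtrees of positive degree, so every non-constant component has degree one. Suppose instead that it preserves every component. Then it fixes all nodes and acts non-trivially on a component with at most two special points. That component is non-constant, so it is a $p$-fold cover of a curve of degree one, and all other components are constant. In both cases $x$ lies on a rational curve of degree one, which is impossible.

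It follows that $G_{p\beta}$ is $p$-integral. Indeed, the virtual class is the intersection of a cone with the zero section of a vector bundle. After passing to the projective completion and then to a flag bundle, $G_{p\beta}$ becomes the degree of a product of first Chern classes on a cycle with integer coefficients. The ambient stack is proper and its stabilizers have order prime to $p$. So a prime-to-$p$ power of each line bundle descends to the coarse space, and the degree lies in $\ZZ_{(p)}$.

Now suppose the series equals $e^{at} \sum_j R_j t^j$ with $a \neq 0$. This expression is unique, so $a$ and the $R_j$ are rational, and $R_0 = 1$. For large $p$,
\[ p!\, G_{p\beta} = \sum_j R_j\, p(p-1)\cdots(p - j + 1)\, a^{p - j} \equiv a^p \not\equiv 0 \pmod p. \]
This contradicts the $p$-integrality of $G_{p\beta}$.
\end{proof}

\begin{lemma}\label{l:free}
The free classes span $\Lambda \otimes \QQ$, and they generate the cone $\Mov(X)$.
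\end{lemma}

\begin{proof}
Rational curves span $\Lambda \otimes \QQ$ by the cone theorem. Attach many general very free teeth to a rational curve and smooth a subcomb \cite[II.7.9, IV.3.9]{Ko}. This writes its class as a free class minus a sum of free classes, and proves the first claim.

By \cite{Ar}, $\Mov(X)$ is rational polyhedral. Each of its extremal rays is spanned by the pullback of a curve in a general fiber of a Mori fiber space $X' \to B$, where $X \dashrightarrow X'$ is a run of the minimal model program. That fiber is a klt Fano variety, so its smooth locus contains a free rational curve \cite[Theorem~1.1]{Xu}. A general deformation of this curve avoids any given subset of codimension two in $X'$. It therefore lifts to a free curve on $X$ spanning the ray.
\end{proof}

\section{Exponential factors and semisimplicity}
In this section we show that the spectrum controls the irregularity of every summand of $\cM$. We then state the theorem of Mochizuki that we use.

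\subsection{Quantum Steenrod operations}\label{s:steenrod}
Let $p$ be a large prime and let $z$ be a variable of degree one. Consider the operators $\nabla^z_D = z\partial_D + D*$ on $H^{ev}(X, \FF_p) \otimes \FF_p[\Lambda][z]$. We state the following for even classes, with the odd equivariant parameter set to zero.

\begin{theorem}[\cite{SW}]\label{t:SW}
To each $b \in H^{ev}(X, \FF_p) \otimes \FF_p[\Lambda]$ one can attach an $\FF_p[\Lambda][z]$-linear operator $Q\Sigma_b$ with the following properties.
\begin{enumerate}
\item $Q\Sigma_b$ commutes with every $\nabla^z_D$.
\item The map $b \mapsto Q\Sigma_b$ is a ring homomorphism for the quantum product, and $Q\Sigma_{q^\beta b} = q^{p\beta} Q\Sigma_b$.
\item For $D \in \Lambda^\vee$, the operator $Q\Sigma_D$ is homogeneous of degree $p$ and equals $(D*)^p$ at $z = 0$. Its $q^0$-term is cup product by $D^p - z^{p-1}D$. Its other terms involve only $q^\beta$ with $c \cdot \beta > 0$.
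\end{enumerate}
\end{theorem}

The \emph{$p$-curvature} of a connection on a torus in characteristic $p$ consists of the commuting linear operators $\Theta_D = \nabla_D^p - \nabla_D$.

\begin{lemma}[cf.\ \cite{Ch}]\label{l:chen}
Every joint eigenvalue of the operators $-\Theta_D$ on $\cM$ modulo $p$ is the $p$th power of a joint eigenvalue of the operators $D*$.
\end{lemma}

\begin{proof}
Put $R_D = (\nabla^z_D)^p - z^{p-1}\nabla^z_D - Q\Sigma_D$. This operator is linear, is homogeneous of degree $p$, and commutes with the connection. It vanishes at $z = 0$ and has no $q^0$-term. Let $q^\beta R_{D, \beta}$ be a non-zero term with $c \cdot \beta$ minimal. Then
\[ z(D' \cdot \beta) R_{D, \beta} + [N_{D'}, R_{D, \beta}] = 0 \qquad \text{for all } D' \in \Lambda^\vee. \]
Since $N_{D'}$ is nilpotent, $\beta \in p\Lambda$. So every term of $R_D$ has $q$-degree at least $p$ and is divisible by $z$. By homogeneity $R_D$ strictly lowers cohomological degree, and hence it is nilpotent.

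Set $z = -1$. All the operators involved commute, so the $-\Theta_D$ and the $Q\Sigma_D$ have the same joint eigenvalues. By Theorem~\ref{t:SW}(2), every polynomial relation among the $D*$ becomes a relation among the $Q\Sigma_D$ when its coefficients are raised to the $p$th power. The claim follows.
\end{proof}

For a monic $f \in \CC[\Lambda][\lambda]$ with roots $u_1, \ldots, u_m$, put $f^D = \prod_i (\lambda - \partial_D u_i)$. If $f$ is homogeneous, then $f^c = f$. In characteristic $p$, write $f^{(p)}$ for the monic polynomial whose roots are the $p$th powers of those of $f$.

\begin{definition}
Let $\cN$ be a connection on $T$. A homogeneous monic polynomial $f$ is a \emph{spectral polynomial} of $\cN$ if all $f^D$ lie in $\CC[\Lambda][\lambda]$ and the following holds. The data are defined over a finitely generated ring $A \subset \CC$, and at a Zariski dense set of closed points of $\spec A$,
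\begin{equation}\label{e:spectral}
\det(\lambda + \Theta_D) = (f^D)^{(p)} \qquad \text{for all } D \in \Lambda^\vee,
\end{equation}
where $p$ is the residue characteristic.
\end{definition}

The condition is preserved when $A$ is enlarged. If $u_0 \in \CC[\Lambda]$ is homogeneous of degree one, then $f(\lambda + u_0)$ is a spectral polynomial of $(\cN, \nabla + du_0)$.

\begin{proposition}\label{p:spectral}
Every direct summand $\cN$ of $\cM$ has a spectral polynomial $\chi_\cN$ that is a product of irreducible factors of $\chi$.
\end{proposition}

\begin{proof}
Let $\chi_j$ be the irreducible factors of $\chi$. After localizing $A$, they remain geometrically irreducible, separable and distinct at every closed point, and the factorization given by Lemma~\ref{l:du} persists. By Lemma~\ref{l:chen}, the joint eigenvalues of the $-\Theta_D$ on $\cN$ have the form $(\partial_D u)^p$, where $u$ is a root of some $\chi_j$. They form a Galois invariant multiset. So \eqref{e:spectral} holds with $f = \prod_j \chi_j^{m_j}$, for exponents $m_j$ that may depend on the closed point. There are finitely many possible choices of exponents, so one of them occurs on a dense set.
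\end{proof}

\subsection{Exponential factors}
Let $\cS$ be a connection of rank $m$ on $\spec \CC[\epsilon^{\pm 1}]$. By the Hukuhara--Turrittin theorem \cite{Mal}, it has \emph{exponential factors} $g_1, \ldots, g_m \in \epsilon^{-1/e}\CC[\epsilon^{-1/e}]$ at $\epsilon = 0$. Near each ray there is a basis of flat sections $e^{g_i}v_i$, where the matrix $(v_i)$ and its inverse have moderate growth. The connection is regular at $0$ exactly when all the $g_i$ vanish. The next lemma is a form of an argument of Katz \cite{Ka}.

\begin{lemma}\label{l:katz}
Let $f \in \CC[\epsilon^{\pm 1}][\lambda]$ be monic, and let $\Theta$ be the $p$-curvature of $\cS$ in the direction $\epsilon\partial_\epsilon$. Suppose $\det(\lambda + \Theta) = f^{(p)}$ at a dense set of closed points. Then the polar parts of the roots of $f$ at $\epsilon = 0$ are the $\epsilon\partial_\epsilon g_i$, with multiplicities.
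\end{lemma}

\begin{proof}
After ramification we may assume $e = 1$. Put $\gamma_i = \epsilon\partial_\epsilon g_i$. A truncation of the formal gauge transformation puts the connection in the form $\epsilon\partial_\epsilon - \Gamma + B(\epsilon)$. Here $\Gamma = \operatorname{diag}(\gamma_i)$, and $B$ is a matrix of rational functions without poles at $0$. The entries of $B$ with $\gamma_i \neq \gamma_j$ can be removed order by order. This recursion divides only by the leading coefficients of the $\gamma_i - \gamma_j$, so it can be carried out over $A[[\epsilon]]$ for a finitely generated ring $A$.

For large $p$, the $p$-curvature of $\epsilon\partial_\epsilon - \gamma_i$ is $-\gamma_i^p$. On the corresponding block, $\Theta$ is therefore $-\gamma_i^p$ plus a matrix without poles. So the $\gamma_i$ agree with the polar parts of the roots of $f$, in some order, at a dense set of closed points. There are finitely many orders, so they agree over $\CC$.
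\end{proof}

\begin{corollary}\label{c:factors}
Let $f$ be a spectral polynomial of $\cN$.
\begin{enumerate}
\item On the line through any $q \in T$, the exponential factors of $\cN$ at $t = \infty$ are the functions $ut$, where $u$ runs over the roots of $f(q; \lambda)$.
\item Let $D \in \Lambda^\vee$ be primitive and non-negative on the supports of the coefficients of $f$. Then $\cN$ is regular along the toric divisor defined by $D$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{l:katz} to the curves $\epsilon \mapsto \epsilon^D q$. Taking $D = -c$ gives (1). In (2), the roots $u$ are bounded as $\epsilon \to 0$. For general $q$ the roots of $f^D$ on the curve are the $\epsilon\partial_\epsilon u$, and these are bounded too. So $\cN$ is regular on a general transversal curve, and hence along the divisor \cite{De}.
\end{proof}

By \eqref{e:homog}, the restriction of $\cM$ to the line through $q$ is equivalent to $t\partial_t - t\,(c\,*_q) - \mu$. So the linear terms of its exponential factors are the roots of $\chi(q; \lambda)$. Part (1) now shows that $\chi_\cN$ divides $\chi$ and that $\chi_\cM = \chi$.

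\subsection{Semisimplicity}

\begin{theorem}[Mochizuki \cite{Mo}]\label{t:Mo}
Let $\cL$ be a semisimple connection on a complex algebraic torus. Its pullback along any translate of a one-parameter subgroup is semisimple.
\end{theorem}

This is a special case of Kashiwara's conjecture \cite{Kas}, proved in \cite{Mo} with no regularity assumption. The conjecture includes the statement that the nearby cycles of a semisimple holonomic $D$-module have semisimple graded pieces for the monodromy filtration. For a connection, the nearby cycles along a smooth hypersurface are simply the restriction. One applies this repeatedly to translates of subtori, and notes that a finite \'etale pullback preserves semisimplicity.

\section{Toric setup}\label{s:toric}
Fix a direct summand $\cN$ of $\cM$ whose subspace $V \subset H$ contains $\pt$. One choice is $\cN = \cM$. There is also an indecomposable choice. Indeed $N_c^n$ has rank one and image $\CC\,\pt$, so in any decomposition of $\cM$ the class $\pt$ belongs to one of the summands.

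Let $m = \dim V$, and let $u_0$ be the mean of the roots of $\chi_\cN$. It is homogeneous of degree one. Define
\[ \cE = (\cN, \nabla + du_0), \qquad \chi_\cE(\lambda) = \chi_\cN(\lambda + u_0), \qquad \Phi = e^{-u_0}\Psi|_V. \]
Then $\chi_\cE$ is a spectral polynomial of $\cE$, its roots sum to zero, and $\Phi$ satisfies \eqref{e:fund} for the connection of $\cE$. Let $P \subset \NE(X)$ be the cone generated by the supports of the coefficients of $\chi_\cE$.

\subsection{The cone}

\begin{lemma}\label{l:support}
For every rational $D \in P^\vee$, the function $\beta \mapsto D \cdot \beta$ is bounded below on the support of $\Phi$.
\end{lemma}

\begin{proof}
We may assume that $D$ is primitive. By Corollary~\ref{c:factors}(2), the entries of $\Phi$ have moderate growth along the divisor defined by $D$. They are single-valued, so they are meromorphic there.
\end{proof}

\begin{proposition}\label{p:cone}
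The cone $P$ contains the support of $u_0$ and every free class. In particular $P$ is full-dimensional and contains $\Mov(X)$.
\end{proposition}

\begin{proof}
Let $Q \subset \NE(X)$ be the cone generated by $P$ and the support of $u_0$. Put $\widetilde G = (\Phi\, \pt, 1)$, so that $G = e^{u_0}\widetilde G$. By Lemma~\ref{l:support}, every rational $D \in Q^\vee$ is bounded below on the support of $G$. By Proposition~\ref{p:pos}, this support consists of $0$ and the free classes, so it is closed under positive multiples. It therefore lies in $Q$, and so does the support of $\widetilde G = e^{-u_0}G$.

Suppose $Q \neq P$. Then some extremal ray of $Q$ is not contained in $P$. It is spanned by a class $\beta$ in the support of $u_0$, so $c \cdot \beta = 1$. Choose a rational $D \in Q^\vee$ that vanishes only on this ray. Then $D - \eta c \in P^\vee$ for small rational $\eta > 0$. By Lemma~\ref{l:support}, $\widetilde G$ has only finitely many terms on the ray. Taking the terms of $G = e^{u_0}\widetilde G$ on the ray gives
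\[ \sum_{k \geq 0} G_{k\beta}t^k = e^{at}R(t), \]
where $R$ is a polynomial and $a \neq 0$ is the coefficient of $q^\beta$ in $u_0$. This contradicts Lemma~\ref{l:nonexp}, so $Q = P$. The last claim follows from Lemma~\ref{l:free}.
\end{proof}

\subsection{Extending the connection}
Put $Y = \spec \CC[P \cap \Lambda]$. It contains $T$ as its open orbit. Lines through points of $Y$ are defined as before, and they tend to the vertex as $t \to 0$.

\begin{proposition}\label{p:extend}
The bundle $\cE$ extends to an algebraic vector bundle $\overline\cE$ on $Y$ that is preserved by the operators $\nabla_D$. The map $\Phi$ extends to an isomorphism $V \otimes \cO_Y^{an} \to \overline\cE^{an}$.
\end{proposition}

\begin{proof}
Let $\pi: \widetilde Y \to Y$ be a toric resolution. Its boundary divisors correspond to elements of $P^\vee$, so $\cE$ is regular along them by Corollary~\ref{c:factors}(2). The monodromy is unipotent. Hence $\cE$ has an algebraic logarithmic extension $\widetilde\cE$ to $\widetilde Y$ with nilpotent residues \cite{De, AB}. Such an extension is unique in the analytic category, so by \eqref{e:fund} the map $\Phi$ identifies $\widetilde\cE^{an}$ with $V \otimes \cO^{an}_{\widetilde Y}$. Put $\overline\cE = \pi_*\widetilde\cE$. By GAGA for the proper map $\pi$, its analytification is $V \otimes \cO_Y^{an}$.
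\end{proof}

\begin{lemma}\label{l:lines}
Let $y \in Y$ be a point other than the vertex. The pullback of $(\overline\cE, \nabla_c)$ to the line through $y$ is regular at $t = 0$, with monodromy $\exp(2\pi i N_c)$. Its exponential factors at $t = \infty$ are the functions $ut$, where $u$ runs over the roots of $\chi_\cE(y; \lambda)$.
\end{lemma}

\begin{proof}
The first claim follows from Proposition~\ref{p:extend}. For the second, spread out $\overline\cE$ over a finitely generated ring. The identity $\det(\lambda + \Theta_c) = \chi_\cE^{(p)}$ holds on the dense torus, and hence on all of $Y$. Now apply Lemma~\ref{l:katz}.
\end{proof}

\section{Proof of the main theorem}
We keep the notation of Section~\ref{s:toric}. We first describe the connection on an orbit where the spectrum collapses, and then show that no such orbit exists.

\subsection{A collapsing orbit}
Let $\sigma \neq 0$ be a face of $P$, and let $T_\sigma \subset Y$ be the corresponding orbit. Its closure is $\spec \CC[\sigma \cap \Lambda]$. Choose a complement to $\sigma^\perp$ in $\Lambda^\vee \otimes \QQ$ that contains $c$. The operators $\nabla_D$, with $D$ in this complement, make $\cF = \overline\cE|_{T_\sigma}$ a connection with commuting unipotent monodromy. For a function $u$, write $\cO(e^u)$ for the connection $(\cO, d - du)$.

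\begin{lemma}\label{l:ext}
Let $v \neq 0$ be a regular function on $T_\sigma$ that is homogeneous of degree one and vanishes somewhere. Then the algebraic de Rham group $H^1(T_\sigma, d + dv)$ is zero.
\end{lemma}

\begin{proof}
Since there is a monomial of degree one, we can write $T_\sigma = \CC^* \times T'$ and $v = t f(w)$. The open set $T^\circ = \{v \neq 0\}$ is the product of $\CC^*$, with coordinate $v$, and $\{f \neq 0\}$. The cohomology of $(\CC^*, d + dv)$ is spanned by $dv/v$. By the K\"unneth formula, $dv/v$ also spans $H^1(T^\circ, d + dv)$.

Let $\eta$ be a $(d + dv)$-closed algebraic one-form on $T_\sigma$. By the above, there are $a \in \CC$ and $g \in \cO(T^\circ)$ with
\[ e^v\eta = a\, e^v \frac{dv}{v} + d(e^v g). \]
The left side is closed and holomorphic on $T_\sigma$. Integrating over a small loop around a component of $\{v = 0\}$ gives $a = 0$. Then $d(e^v g)$ is holomorphic, so $g$ has no poles and $\eta$ is exact.
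\end{proof}

\begin{proposition}\label{p:face}
Suppose that all roots of $\chi_\cE$ vanish at some point $y_0 \in T_\sigma$. Then there are distinct $u_1, \ldots, u_l \in \CC[\sigma \cap \Lambda]$, homogeneous of degree one, and a decomposition $V = \bigoplus_j V_j$ into non-zero subspaces stable under all $N_D$, such that:
\begin{enumerate}
\item for $\alpha \in V_j$, the section $e^{-u_j}\Phi\alpha$ of $\cF$ is algebraic;
\item $\chi_\cE = \prod_j (\lambda - u_j)^{\dim V_j}$ on $T_\sigma$;
\item $l \geq 2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cL$ be a simple subquotient of $\cF$, and let $W$ be the corresponding subquotient of $V$.

\emph{Step 1: $N_c = 0$ on $W$.} By Lemma~\ref{l:lines}, the pullback of $\cL$ to the line through $y_0$ is regular at $0$ and $\infty$. By Theorem~\ref{t:Mo} it is semisimple. So its monodromy $\exp(2\pi i N_c)$ is both semisimple and unipotent.

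\emph{Step 2: on every line, $\cL$ is a direct sum of connections $\cO(e^{ut})$.} By Theorem~\ref{t:Mo} the pullback is a direct sum of simple connections. Let $\cS$ be one of them. It is regular at $0$ with trivial monodromy, so it extends to a connection on $\Aff^1$. By Lemma~\ref{l:lines} its exponential factors at $\infty$ are linear in $t$. After a twist we may assume that one of them is zero. Then the irregularity of $\cS$ at $\infty$ is less than its rank. The index formula \cite{De, Mal} gives
\[ \dim H^0(\Aff^1, \cS) - \dim H^1(\Aff^1, \cS) = \rk \cS - \operatorname{Irr}_\infty \cS > 0. \]
So $\cS$ has a non-zero algebraic flat section. Since it is simple, it is trivial of rank one.

\emph{Step 3: $\cL \cong \cO(e^u)$ for a root $u \in \CC[\sigma \cap \Lambda]$ of $\chi_\cE|_{T_\sigma}$.} Apply Step~2 to a line that is generic over a countable field of definition. It shows that, over a finite extension of $\CC(T_\sigma)$, the module $(\cL, \nabla_c)$ is a direct sum of rank one exponentials. Let $\Pi$ project onto an isotypic component. The commutator $[\nabla_D, \Pi]$ commutes with $\nabla_c$, so it preserves the isotypic components. As the derivative of an idempotent, it is also off-diagonal with respect to $\Pi$. Hence it is zero.

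So $\Pi$ is a flat section of $\End \cL$ whose entries are algebraic functions. Its monodromy orbit is finite and the monodromy is unipotent, so it is single-valued and hence rational. Since $\cL$ is simple, $\Pi = 1$. Thus there is only one exponent $u$. It is a Galois invariant root of $\chi_\cE$, so it lies in $\CC[\sigma \cap \Lambda]$ and is homogeneous of degree one.

Choose $\alpha \neq 0$ in $W$ fixed by the monodromy, and pair $e^{-u}\Phi\alpha$ with an algebraic section of $\cL^\vee$. By Proposition~\ref{p:extend}, the result is a series $\sum_{k \geq k_0} a_k$ of Laurent polynomials with $\deg a_k = k$. It is algebraic on a very general line, so only finitely many $a_k$ are non-zero. Hence $e^{-u}\Phi\alpha$ is algebraic. It spans a subconnection isomorphic to $\cO(e^u)$, which must be all of $\cL$.

\emph{Step 4: splitting.} Let $u_1, \ldots, u_l$ be the distinct functions that arise in Step~3. They all vanish at $y_0$. By Lemma~\ref{l:ext}, every extension of $\cO(e^{u_i})$ by $\cO(e^{u_j})$ splits when $i \neq j$. So $\cF = \bigoplus_j \cF_j$, where $\cF_j$ is an iterated extension of copies of $\cO(e^{u_j})$. Let $V_j$ correspond to $\cF_j$. It is stable under $N_D$ for $D$ in the chosen complement. For $D \in \sigma^\perp$, the operator $\nabla_D$ is a flat algebraic endomorphism of $\cF$. It preserves each $\cF_j$, so $V_j$ is stable under these $N_D$ as well.

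The connection $\cF_j \otimes \cO(e^{-u_j})$ is an iterated extension of trivial connections, so it is regular. The map $e^{-u_j}\Phi$ is a flat isomorphism onto it from the regular connection $(V_j \otimes \cO, \partial_D - N_D)$, so it is algebraic. This proves (1), and (2) follows from Lemma~\ref{l:lines}.

Finally, $P$ is generated by the supports of the coefficients of $\chi_\cE$, so $\chi_\cE \neq \lambda^m$ on $T_\sigma$. The roots sum to zero, so $l \geq 2$.
\end{proof}

\subsection{The case of index at least two}
If there are no classes of degree one, the theorem follows at once.

\begin{theorem}\label{t:index}
Suppose no class in $\NE(X) \cap \Lambda$ has degree one, as is the case when $X$ has index at least two. Let $P$ be the cone generated by the supports of the coefficients of $\chi$. Then $\Mov(X) \subset P \subset \NE(X)$, and the roots of $\chi$ all coincide only at the vertex of $\spec \CC[P \cap \Lambda]$.
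\end{theorem}

\begin{proof}
Take $\cN = \cM$. Then $u_0 = 0$ and $\chi_\cE = \chi$, so the roots coincide exactly when they all vanish. The inclusions follow from Proposition~\ref{p:cone}. If the roots vanished at a point other than the vertex, Proposition~\ref{p:face} would give a non-zero element of degree one in $\CC[P \cap \Lambda]$.
\end{proof}

\subsection{The general case}
When there are classes of degree one, we must carry the splitting of Proposition~\ref{p:face} from $T_\sigma$ to $T$.

\begin{proposition}\label{p:lift}
Under the hypothesis of Proposition~\ref{p:face}, the connection $\cE$ is decomposable.
\end{proposition}

\begin{proof}
If $\sigma = P$, then $T_\sigma = T$ and there is nothing more to prove. Otherwise choose an integral $D$ in the relative interior of $\sigma^\perp \cap P^\vee$. For every $q \in T$, the map $\epsilon \mapsto \epsilon^D q$ extends to $\epsilon = 0$, with value in $T_\sigma$.

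\emph{Step 1: choices.} Choose $q^* \in T$ such that the $u_j$ take distinct values $a_j$ at $\lim_{\epsilon \to 0}\epsilon^D q^*$. Number them so that $a_1$ is a vertex of their convex hull. Put $d_j = \dim V_j$, and let $\Sigma$ be the finite set of numbers $\sum_j k_j a_j$ with integers $0 \leq k_j \leq d_j$.

Choose three angles $\theta$ that cut the plane into sectors of opening less than $\pi$, and for which $\ell_\theta(a) = \operatorname{Re}(e^{i\theta}a)$ is injective on $\Sigma$. Choose $\eta > 0$ so that the values of each $\ell_\theta$ on $\Sigma$ differ by more than $3m\eta$. There is an $\epsilon_0 > 0$ with the following property. For $q$ near $q^*$ and $|\epsilon| \leq \epsilon_0$, exactly $d_j$ roots of $\chi_\cE(\epsilon^D q; \lambda)$ lie at distance less than $\eta$ from $a_j$.

\emph{Step 2: growth near the boundary.} Fix such a $q$, one of the angles $\theta$, and an index $j$. Put $b = \ell_\theta(a_j) + \eta$. Measure norms using an algebraic embedding of $\overline\cE$ as a subbundle of a trivial bundle on $Y$. For $0 < |\epsilon| \leq \epsilon_0$, let $F(\epsilon) \subset V$ be the subspace of $\alpha$ whose growth rate
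\[ \limsup_{r \to \infty}\ r^{-1}\log\big\|\Phi(re^{i\theta} \cdot \epsilon^D q)\,\alpha\big\| \]
is less than $b$. By Corollary~\ref{c:factors}(1), the growth rates of non-zero vectors are the values of $\ell_\theta$ on the roots. None of them equals $b$, and $\dim F(\epsilon)$ is the sum of the $d_i$ with $\ell_\theta(a_i) \leq \ell_\theta(a_j)$.

By \eqref{e:homog}, after the gauge transformation $t^\mu$ the connection matrix in the $\epsilon$-direction is $O(|t|)$, uniformly on the circle $|\epsilon| = \epsilon_0$. Parallel transport along an arc of length $s$ therefore changes norms by a factor of at most $|t|^K e^{Ks|t|}$ for large $|t|$, where $K$ is a constant. So growth rates vary continuously under parallel transport, and they cannot cross $b$. Thus the $F(\epsilon)$ form a local system on the circle. They are invariant under $\exp(2\pi i N_D)$, and hence under $N_D$. By \eqref{e:fund} they are all equal to one subspace $F$.

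The same estimate and the compactness of the circle give a constant $K'$ such that
\[ \big\|\Phi(re^{i\theta} \cdot \epsilon^D q)\,\alpha\big\| \leq K' e^{br}\|\alpha\| \qquad \text{for } \alpha \in F,\ r \geq 1,\ |\epsilon| = \epsilon_0. \]
By Proposition~\ref{p:extend} and the maximum principle, this bound also holds at $\epsilon = 0$. Proposition~\ref{p:face}(1) then shows that $F$ is contained in the sum of the $V_i$ with $\ell_\theta(a_i) \leq \ell_\theta(a_j)$. The two spaces have the same dimension, so they are equal. In particular $V_j \subset F$.

We have found an open set $\Omega \subset T$, in the classical topology, such that
\begin{equation}\label{e:growth}
\big\|\Phi(re^{i\theta} \cdot q)\,\alpha\big\| = O\big(e^{(\ell_\theta(a_j) + \eta)r}\big) \qquad \text{for } q \in \Omega,\ \alpha \in V_j,
\end{equation}
for every $j$ and each of the three angles $\theta$.

\emph{Step 3: algebraicity.} Let $W$ be either $V_1$ or $\bigoplus_{j > 1}V_j$. Put $d = \dim W$, and let $a_W$ be the sum of the $d_j a_j$ with $V_j \subset W$. Apply $\Phi$ to a basis of $W$, and let $s$ be the exterior product of the resulting sections. Since $W$ is stable under the nilpotent operators $N_{D'}$, $D' \in \Lambda^\vee$, the section $s$ of $\bigwedge^d\cE$ is flat.

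Let $q \in \Omega$. On the line through $q$, the exponential factors of $\bigwedge^d\cE$ are the functions $U't$, where $U'$ is a sum of $d$ roots. Because $a_1$ is a vertex, exactly one of these sums lies within $m\eta$ of $a_W$. Call it $U$. For every other sum, $\ell_\theta(U')$ differs from $\ell_\theta(a_W)$ by more than $2m\eta$. By \eqref{e:growth}, no factor with $\ell_\theta(U') > \ell_\theta(U)$ occurs in $s$ along the ray of angle $\theta$. So $e^{-Ut}s(t \cdot q)$ has polynomial growth along the three rays. It is an entire function of $t$ of exponential type. By the Phragm\'en--Lindel\"of theorem it is a polynomial.

The components of $s(t \cdot q)$ in a basis of $\bigwedge^d H$ lie in $\CC[\Lambda][[t]]$. We have shown that their ratios are rational in $t$ at a point of $\Omega$ that is generic over the countable field generated by all the coefficients. So the ratios lie in $\CC(\Lambda)(t)$. By homogeneity, the ratios of the components of $s$ are rational functions on $T$. These components are the Pl\"ucker coordinates of the flat subbundle $\Phi(W \otimes \cO^{an})$, which is therefore algebraic. The two choices of $W$ give complementary non-zero subconnections of $\cE$.
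\end{proof}

We can now prove the main result.

\begin{theorem}\label{t:general}
Let $\cN$ be an indecomposable summand of $\cM$ whose subspace contains $\pt$. Put $\chi_0 = \chi_\cN$, and let $P$ be as in Section~\ref{s:toric}. Then $\Mov(X) \subset P \subset \NE(X)$, and $\chi_0$ is a monic factor of $\chi$ with coefficients in $\CC[P \cap \Lambda]$. Its roots all coincide only at the vertex of $Y = \spec \CC[P \cap \Lambda]$.
\end{theorem}

\begin{proof}
We saw after Corollary~\ref{c:factors} that $\chi_0$ divides $\chi$. Proposition~\ref{p:cone} gives the inclusions, and it shows that $\chi_0(\lambda) = \chi_\cE(\lambda - u_0)$ has coefficients in $\CC[P \cap \Lambda]$. The roots of $\chi_0$ coincide exactly when those of $\chi_\cE$ all vanish. If this happened away from the vertex, then $\cE$, and hence $\cN$, would be decomposable by Proposition~\ref{p:lift}.
\end{proof}

\section{The spectral map}
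In this section we deduce Theorem~\ref{t:main2} and apply the main result to contractions of $X$.

\subsection{Finiteness}
Let $P$, $Y$ and $\chi_0$ be as in Theorem~\ref{t:general}. For $y \in Y$ put
\[ |y|_P = \max_{0 \neq \beta \in P \cap \Lambda}|y^\beta|^{1/(c \cdot \beta)}. \]
The maximum is attained on any finite set of generators of the semigroup $P \cap \Lambda$. Let $\delta_0(y)$ be the largest distance between two roots of $\chi_0(y; \lambda)$.

\begin{theorem}\label{t:cons}
The coefficients of $\chi_\cE$ define a finite morphism $Y \to \Aff^{m-1}$. Moreover:
\begin{enumerate}
\item there is a $\kappa > 0$ with $\kappa\,|y|_P \leq \delta_0(y) \leq \kappa^{-1}|y|_P$ for all $y \in Y$;
\item the map $q \mapsto \chi(q; \lambda)$ has finite fibers on $T$;
\item the locus in $T$ where $\chi$ has at most $j$ distinct roots has dimension at most $j - 1$, and it is empty for $j = 1$.
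\end{enumerate}
\end{theorem}

\begin{proof}
The coefficients of $\lambda^{m-2}, \ldots, \lambda^0$ in $\chi_\cE$ are homogeneous of positive degree. By Theorem~\ref{t:general}, their only common zero is the vertex. By the graded Nakayama lemma, $\CC[P \cap \Lambda]$ is finite over the subring that they generate.

The functions $\delta_0$ and $|\cdot|_P$ are continuous, scale by $|t|$ under $y \mapsto t \cdot y$, and vanish only at the vertex. The set $\{|y|_P = 1\}$ is compact. This proves (1).

The polynomial $\chi(q; \lambda)$ has finitely many monic factors. So it determines $\chi_0(q; \lambda)$, and hence $\chi_\cE(q; \lambda)$, up to finitely many choices. This proves (2).

The monic polynomials of degree $m$ whose roots sum to zero and take at most $j$ values form a set of dimension at most $j - 1$. For $j = 1$ this set is $\{\lambda^m\}$, and its preimage is the vertex, which is not in $T$. This proves (3).
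\end{proof}

Since $\delta \geq \delta_0$ and $P \supset \Mov(X)$, Theorem~\ref{t:main2} follows.

\begin{example}
For $X = \PP^1 \times \PP^1$ we have
\[ \chi = \lambda^4 - 8(q_1 + q_2)\lambda^2 + 16(q_1 - q_2)^2. \]
Each of the two non-constant coefficients vanishes somewhere on $T$, so cancellation does occur. The two vanish together only at the vertex of $\CC^2$. The spectral map has degree two, so it need not be injective.
\end{example}

\subsection{Contractions}
A contraction $X \to X'$ that is not an isomorphism corresponds to a non-zero face $\tau$ of $\NE(X)$. Let $T_\tau$ be the corresponding orbit in $\spec \CC[\NE(X) \cap \Lambda]$. Its points parametrize the quantum products that count only the contracted curves.

\begin{corollary}
If $\dim X' < \dim X$, then $c\, *_q$ has at least two distinct eigenvalues for every $q \in T_\tau$. If $X$ has index at least two, then for any contraction, either $c\, *_q$ has at least two distinct eigenvalues for every $q \in T_\tau$, or it is nilpotent for every $q \in T_\tau$.
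\end{corollary}

\begin{proof}
The toric map $\spec \CC[\NE(X) \cap \Lambda] \to \spec \CC[P \cap \Lambda]$ sends $T_\tau$ into the orbit of the face $\tau \cap P$. This orbit is the vertex exactly when $\tau \cap P = 0$. A contraction with $\dim X' < \dim X$ contracts a free curve, so in that case $\tau \cap P \neq 0$. Now apply Theorem~\ref{t:general} for the first claim and Theorem~\ref{t:index} for the second.
\end{proof}

\end{document}
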